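# Sharp minimax rates for noise covariance estimation with an unknown design covariance

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the minimax risk, up to constant factors, of estimating the noise covariance in a $T$-task linear regression whose $p$ covariates have an unknown covariance $\Sigma$. There are $n$ labelled and $N-n$ unlabelled observations, and the results hold for all $n,N,p,T$. We solve the problem both with and without a bound on the condition number of $\Sigma$. Without such a bound, the single-task rate is $n^{-1/2}$ for $p/n$ fixed below one, $n^{-1/3}$ at $p=n$, and $(\log n)^{-2}$ for $p/n$ fixed above one. We also determine how much unlabelled data, or how accurate a prior estimate of $\Sigma$, is needed to recover the known-$\Sigma$ rate.

## 1. Introduction

We observe independent $x_1,\dots,x_N\sim N(0,\Sigma)$ in $\mathbb R^p$. For the first $n\le N$ of them we also observe
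$$y_i=B^\top x_i+e_i\in\mathbb R^T,$$
with independent noise $e_i\sim N(0,S)$. All of $\Sigma,B,S$ are unknown. For $0\le\ell<1$, let $\Theta_\ell$ be the set of parameters with
$$\Sigma\text{ invertible},\qquad \ell I\preceq\Sigma\preceq I,\qquad \|B\|\le1,\qquad \|S\|\le1,$$
where $\|\cdot\|$ is the operator norm. Put
$$\mathcal R_\ell=\inf_{\hat S}\sup_{\Theta_\ell}\Big(\tfrac1T\,\mathbb E\|\hat S-S\|_F^2\Big)^{1/2},\qquad \gamma=\frac pN,\qquad \varepsilon=\frac{\sqrt{T(n+p)}}{n}.$$
For $T=1$ this is the problem of estimating the residual variance, which underlies the estimation of signal-to-noise ratios and heritability.

### 1.1 Previous results

**Known $\Sigma$.** For $T=1$ the rate is $\varepsilon$ (Dicker [4], Verzelen and Gassiat [10]). Tan, Romon and Bellec [9] attain order $\varepsilon$ for many tasks when $p\lesssim n$. They identify knowledge of $\Sigma$ as a limitation, and suggest using a plug-in estimate or unlabelled data.

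**Unknown $\Sigma$, invertible sample covariance.** Least squares applies when $p<n$. Related positive results are due to Celentano and Montanari [1] and to Chen, Liu and Mukherjee [2].

**Unknown $\Sigma$, $p>n=N$, $T=1$.** Consistent estimation is impossible when $p\ge n^{1+c}$ [5, 10]. The best noise-variance bound I know is that of Kong and Valiant [5]. For $p\asymp n$ it gives error $\exp(-c\log n/\log\log n)$ if $\ell>0$, and $(\log\log n/\log n)^2$ if $\ell=0$. Their lower bounds for these classes do not reach $p\asymp n$. Optimal functional estimation in that regime is listed as an open problem in [7].

**Linear functionals.** Lu [6] recently found the minimax mean squared error $n^{-\omega}$ for a linear functional $v^\top B$, with $\omega$ as in (1) below. He takes $T=1$ and $N=n$, fixes $\ell>0$, keeps $p/n$ in a compact subset of $(1,\infty)$, and assumes that all moments are finite.

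### 1.2 New results

Put $a=1-\ell$. Let $\omega=1$ if $\gamma\le1$. For $\gamma>1$ let
$$\omega=\frac{F(1)}{F(\sqrt\gamma)}\in(0,1),\qquad F(u)=\int_a^u\frac{dv}{\sqrt{v(v-a)(1-av/\gamma)}}.\tag{1}$$
This is the harmonic measure at $0$ of the circle $|t-1|=\sqrt\gamma$, in the disc slit along $[\ell,1]$.

If $\varepsilon\ge1/3$, then $\mathcal R_\ell\asymp1$ by (5) below. So assume $\varepsilon\le1/3$.

**Theorem 1 (bounded condition number).** Fix $0<\ell<1$. For all $n,N,p,T$,
$$\mathcal R_\ell\asymp\varepsilon^{\omega}\sqrt L,\qquad L=1+\min\Big\{\log\frac1\varepsilon,\ \frac1{|\gamma-1|}\Big\},$$
with constants depending only on $\ell$.

**Theorem 2 (no conditioning assumption).** For all $n,N,p,T$, with absolute constants,
$$\mathcal R_0\asymp\begin{cases}\varepsilon/\sqrt{1-\gamma},&\gamma\le1-\varepsilon^{2/3},\\[2pt] \varepsilon^{2/3},&|\gamma-1|\le\varepsilon^{2/3},\\[2pt] (\gamma-1)\big/\log^2\!\big(e(\gamma-1)/\varepsilon^{2/3}\big),&1+\varepsilon^{2/3}\le\gamma\le2,\\[2pt] \big(1+\log(1/\varepsilon)/\log\gamma\big)^{-2},&\gamma\ge2.\end{cases}$$

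Suppose next that we know a matrix $\Sigma_0$ with $(1-a)\Sigma_0\preceq\Sigma\preceq\Sigma_0$. Whitening by $\Sigma_0$ leads to $\Theta_{1-a}$, where $a$ may now tend to zero.

**Theorem 3 (approximately known covariance).** Let $1<\gamma_0\le\gamma\le\gamma_1$ and $0<a\le1/2$. Then
$$\mathcal R_{1-a}\asymp\varepsilon^\omega,\qquad 1-\omega\asymp1/\log(1/a),$$
with constants depending only on $\gamma_0,\gamma_1$.

**Non-Gaussian data.** For $p\ge N$, all the upper bounds hold under four moments, with constants depending also on a number $M\ge3$. Precisely, let $x=A\xi$ with $A$ square, where $\xi$ has independent standardized coordinates and $\mathbb E\xi_j^4\le M$. Let the noise be centered and independent of $x$, with $\mathbb E(v^\top e)^4\le M(v^\top Sv)^2$ for all $v$.

For $T=1$, $N=n$ and fixed $\gamma$, the rates are as follows.

| | $\gamma<1$ | $\gamma=1$ | $\gamma>1$ |
|---|---|---|---|
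| $\Sigma$ known | $n^{-1/2}$ | $n^{-1/2}$ | $n^{-1/2}$ |
| $\Sigma$ unknown, $\ell>0$ | $n^{-1/2}$ | $(\log n/n)^{1/2}$ | $n^{-\omega/2}$ |
| $\Sigma$ unknown, $\ell=0$ | $n^{-1/2}$ | $n^{-1/3}$ | $(\log n)^{-2}$ |

Along sequences with $\varepsilon\to0$, the theorems settle when the two remedies suggested in [9] can work, and when consistency is possible at all.

- For fixed $\ell$, unlabelled data restore the rate $\varepsilon$ if and only if $\limsup p/N<1$.
- In the setting of Theorem 3, a prior estimate of $\Sigma$ restores the rate $\varepsilon$ if and only if $a\le\varepsilon^c$ for some fixed $c>0$.
- For fixed $\ell$, consistent estimation is possible if and only if $\log_+(p/N)=o(\log(1/\varepsilon))$.

The exponent $\omega$ and the filter $C_k$ of Section 4 are due to Lu [6]. In his regime, Theorem 1 is the analogue of his theorem for the noise variance. To my knowledge, the sharp rates are new for ill-conditioned designs, both critical windows, unlabelled data, growing $T$, unbounded $p/N$, and $\ell\to1$. The proofs do not rely on [6]. I do not address computation or adaptation to unknown spectral bounds.

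**Conventions.** In proving the theorems we may assume that $\varepsilon$ is smaller than a suitable constant, since otherwise both sides have order one. We use the Gaussian Poincaré inequality and two standard facts about a standard Gaussian matrix $G$; see [3].

- If $G$ is $p\times K$ and $C\succeq0$, then $\mathbb E\|C^{1/2}G\|\le\sqrt{\operatorname{tr}C}+\sqrt{K\|C\|}$ (Chevet–Gordon).
- If $G$ is $N\times q$, the square roots of the eigenvalues of $GG^\top$ lie within $\sqrt N+t$ of $\sqrt q$, except with probability $2e^{-t^2/2}$.

## 2. Two estimators

Let $f(t)=\sum_kf_k(1-t)^k$ have real coefficients and be holomorphic near the disc $|t-1|\le R$. Write $\|f\|_R^2=\sum_kf_k^2R^{2k}$. This is the mean of $|f|^2$ over the circle $|t-1|=R$.

**Proposition 4.** Let $R>1$ and $R^2\ge\gamma$. Put $P=R^2N$ and $\varepsilon_R=\sqrt{TP}/n$. Then, also in the four-moment model,
$$\mathcal R_\ell\lesssim\sup_{\ell\le t\le1}|t-t^2f(t)|+\varepsilon_R(1+\|f\|_R).$$

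The estimator is a U-statistic of the kind used in [2, 5]. What is needed here is a variance bound with no loss in the degree, for degrees up to $n^{1/3}$.

**Proof.** *Step 1: the estimator.* Since $\mathcal R_\ell\le1$, we may assume $\varepsilon_R$ is small. Then $n\ge\varepsilon_R^{-2}$ is large. Put $D=\lfloor\varepsilon_R^{-2/3}\rfloor$, so that $D^3\le n\le P$. For $0<t\le1$, Cauchy–Schwarz gives
$$t^2\Big|\sum_{k>D}f_k(1-t)^k\Big|\le\|f\|_R\,t^{3/2}e^{-(D+1)t}\le\varepsilon_R\|f\|_R .$$
So we may assume that $f$ has degree at most $D$. Define
$$\hat S=\frac1n\sum_{i\le n}y_iy_i^\top-\sum_{k\le D}f_k\operatorname{Avg}\Big[y_{i_0}x_{i_0}^\top\prod_{l=1}^k(I-x_{i_l}x_{i_l}^\top)\,x_{i_{k+1}}y_{i_{k+1}}^\top\Big].$$
The average runs over distinct indices in $\{1,\dots,N\}$ with $i_0,i_{k+1}\le n$. We have
$$\mathbb E\hat S-S=B^\top(\Sigma-\Sigma^2f(\Sigma))B,$$
which gives the bias term.

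The matrix $\hat S$ is symmetric. By polarization it therefore suffices to show, for $T=1$, that its variance is $\lesssim(P/n^2)(1+\|f\|_R^2)$. Its first sum has variance $O(1/n)$, so we study the second.

*Step 2: orthogonal expansion.* Append the standardized noise to $\xi$ and a zero column to $A$. Then $x=A\xi$ and $y=\alpha^\top\xi$, with $\xi\in\mathbb R^{p+1}$ and $|\alpha|^2\le2$. Put
$$\Xi_i=\xi_i\xi_i^\top-I,\qquad Q(z)=A^\top(z-\Sigma)^{-1}A.$$
In an eigenbasis of $A^\top A$, the matrix $Q(z)$ is diagonal. Its entries are $q_t(z)=t/(z-t)$, where $t$ runs over $0$ and the $p$ eigenvalues of $\Sigma$. For $|z-1|\ge R$ we have $|z-t|\ge R-1+t\ge Rt$. Hence
$$|q_t(z)|\le1/R.\tag{2}$$

Substitute $xx^\top=\Sigma+A\Xi A^\top$ and $xy=A(I+\Xi)\alpha$, and expand. Group the terms by the number $j$ of interior factors $\Xi$, and by indicators $h,h'\in\{0,1\}$ of a factor $\Xi$ at each end. Put $m=j+h+h'$. The group with $m=0$ is the mean. By Cauchy's formula, each other group equals
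$$V=\sum_{\mathbf i}w(\mathbf i)\Lambda(\Xi_{i_1},\dots,\Xi_{i_m}),$$
where
$$\Lambda(\Xi_1,\dots,\Xi_m)=\frac1{2\pi i}\oint_{|z-1|=R}f(z)\,\alpha^\top Q^{1-h}\Xi_1Q\,\Xi_2\cdots Q\,\Xi_mQ^{1-h'}\alpha\,dz .$$
There are $j+1$ factors $Q$. The weight $w$ is the probability law of the retained indices, and does not depend on $k$ or on the retained positions. Since $D^2\le N$, we have $w\lesssim n^{-h-h'}N^{-j}$.

Terms with different index sets are uncorrelated. So for fixed $h,h'$ the groups are orthogonal, and
$$\mathbb EV^2\lesssim n^{-h-h'}N^{-j}\sum_{\pi\in S_m}\big|\mathbb E\,\Lambda(\Xi_1,\dots,\Xi_m)\Lambda(\Xi_{\pi1},\dots,\Xi_{\pi m})\big|.\tag{3}$$

*Step 3: the sum over permutations.* We have
$$\mathbb E\,\Xi_{ab}\Xi_{cd}=\delta_{ac}\delta_{bd}+\delta_{ad}\delta_{bc}+\kappa_a1_{a=b=c=d},\qquad|\kappa_a|\le M .$$
Fix the two contour variables. Draw each integrand as a path whose $m$ edges are the factors $\Xi$. Each half-edge carries a summation index, each interior vertex carries $Q$, and each end carries $\alpha$ or $Q\alpha$.

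A *gluing* consists of $\pi$ and a choice of one of the first two covariance terms for every edge. It identifies the half-edges of the two paths. The vertices then form two open chains, which are bilinear forms in $\alpha$, and $m-1-d$ cycles, which are traces. Call $d$ the *defect*.

Every term in (3) arises from a gluing and a set $E$ of edges on which the third covariance term is used instead. An edge of $E$ with indices $a,b$ contributes the extra factor $\kappa_a1_{a=b}$.

We first count gluings. Suppose exactly $b$ interior vertices of the first path do not lie in cycles of length two. Every longer cycle contains at least two of them, so $b\le2d$. The gluing is obtained by cutting the first path at these $b$ vertices, then ordering and orienting the pieces. This can be done in at most
$$\binom{m-1}b(b+1)!\,2^{b+1}\le2(4m)^b$$
ways. Hence at most $4(4m)^{2d}$ gluings have defect $d$. Only the identity and the reversal have defect zero.

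Next we bound one term, by an elementary graph estimate in the spirit of [8]. Form a multigraph with one node for each cycle and one root for the two chains together. Its edges are the $m$ edges of the first path, each joining the nodes that contain its half-edges. This multigraph is connected. Let $r(E)$ be the size of a spanning forest of $E$. We claim that the term is at most
$$4M^{|E|}R^{-2j-2}(P+1)^{m-1-d-r(E)} .$$

To see this, treat each edge of $E$ outside the forest by writing $\kappa_a1_{a=b}=\mathbb E[\kappa_a\zeta_a\zeta_b]$, with fresh independent signs $\zeta$. This inserts two diagonal matrices, of norms at most $M$ and $1$. Then remove non-root leaves of the forest one at a time. Summing out a leaf cycle inserts into its neighbour the diagonal part of a matrix product, multiplied by $\operatorname{diag}(\kappa)$. Taking a diagonal part does not increase the operator norm. In the end $m-1-d-r(E)$ traces remain, and (2) proves the claim.

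A spanning tree of the multigraph omits $d+1$ edges. Therefore
$$\sum_EM^{|E|}(P+1)^{-r(E)}\le(1+M)^{d+1}(1+M/P)^m .$$
As $m^2/P$ is small, the terms with $d\ge1$ total $\lesssim R^{-2j-2}P^{m-1}\,m^2/P$. For $d=0$ the multigraph is an $m$-cycle, and the nonempty sets $E$ total $\lesssim R^{-2j-2}P^{m-1}(m/P+1_{m=1})$. The two contour integrations multiply these bounds by at most $R^2\|f\|_R^2$.

There remain the two terms with $d=0$ and $E=\emptyset$. By Cauchy–Schwarz, each is at most the sum of the squared coefficients of $\Lambda$. In the eigenbasis of $A^\top A$, this sum equals $|\alpha|^4p^{m-1}\mathbb Ec_j^2$, where
$$c_j=\frac1{2\pi i}\oint f\,q_{\tau_0}\cdots q_{\tau_j}\,dz .$$
Here $\tau_0,\tau_1,\dots$ are independent random eigenvalues. The first $2-h-h'$ are drawn with weights proportional to the squared coordinates of $\alpha$. The others are uniform on the eigenvalues of $\Sigma$. The law of this sequence does not depend on $j$.

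Since $P^{h+h'-1}n^{-h-h'}\le P/n^2$, we conclude that
$$\mathbb EV^2\lesssim\frac P{n^2}\Big[R^{2j}\,\mathbb Ec_j^2+\|f\|_R^2\Big(\frac{m^2}P+1_{m=1}\Big)\Big].\tag{4}$$

*Step 4: a Bessel inequality.* We claim that $\sum_jR^{2j}c_j^2\le\|f\|_R^2$ for every sequence $(\tau_l)$ in $[0,1]$. The argument is the one behind Littlewood's subordination theorem.

By (2), the functions $b_l=Rq_{\tau_l}$ are holomorphic and bounded by one outside the disc. They also vanish at infinity. So, in $L^2$ of the circle, any finite real sequence $(u_j)$ satisfies
$$\|u_0+b_1(u_1+b_2(u_2+\cdots))\|^2\le u_0^2+\|u_1+b_2(u_2+\cdots)\|^2\le\dots\le\sum_ju_j^2 .$$
Now $R^jc_j$ is the circular mean of $f\cdot\frac{z-1}Rb_0\cdot b_1\cdots b_j$. Hence $|\sum_ju_jR^jc_j|\le\|f\|_R\,|u|$, which proves the claim.

Summing (4) over $j\le D$ and using $D^3\le P$ completes the proof. ∎

**Proposition 5.** If $\gamma<1$, then $\mathcal R_\ell\lesssim\varepsilon/\sqrt{1-\gamma}$.

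**Proof.** By discarding unlabelled rows, we may assume $N\le\max(n,2p)$. Let $X$ be the $N\times p$ design. Let $\Pi$ be the projection onto the orthogonal complement of its columns, which has rank $q=N-p$. Use the Horvitz–Thompson estimator
$$\hat S=\frac1q\sum_{i,j\le n}\frac{\Pi_{ij}}{\pi_{ij}}y_iy_j^\top,\qquad\pi_{ii}=\frac nN,\qquad\pi_{ij}=\frac{n(n-1)}{N(N-1)}\quad(i\ne j).$$
By polarization it suffices to treat $T=1$.

The law of $\hat S$ is unchanged if all $N$ rows have labels and a uniformly random set of $n$ labels is revealed. Given the full data, its mean is $e^\top\Pi e/q$. This has mean $S$ and variance at most $2/q$, which settles the case $N=n$.

Otherwise $N\le2p$. Put $H_{ij}=\Pi_{ij}y_iy_j$. The covariance of the sampling weights of two off-diagonal pairs depends only on their overlap. It is $O(N^2/n^2)$, $O(N/n)$ or $O(1/n)$ for overlap two, one or zero. The diagonal terms contribute $O(N/n)\sum_iH_{ii}^2$. So the conditional variance of $q\hat S$ is at most a constant times
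$$\frac{N^2}{n^2}\sum_{i,j}H_{ij}^2+\frac Nn\sum_i\Big(\sum_jH_{ij}\Big)^2,\qquad\text{where }\sum_jH_{ij}=y_i(\Pi e)_i .$$
By rotation invariance, $|XB|$ is independent of $\Pi$, and given both, the direction of $XB$ is uniform in $\ker\Pi$. Thus $\mathbb E[y_i^4\mid\Pi]\lesssim1+N^2/p^2\lesssim1$. By Cauchy–Schwarz, both sums have expectation $O(q)$. Therefore
$$\operatorname{Var}\hat S\lesssim\frac{N^2}{n^2q}\lesssim\frac p{n^2(1-\gamma)}.\qquad∎$$

## 3. Lower bounds from a conjugate prior

There is a set $\mathcal W$ of at least $\max(2,e^{cT^2})$ symmetric $T\times T$ matrices such that $\|W\|\le1$ and $\|W-W'\|_F^2\ge cT$ for $W\ne W'$. For bounded $T$, take $\pm I$. For large $T$, at least half of the symmetric sign matrices have norm at most $3\sqrt T$. Pack these greedily in Hamming distance and rescale.

Write $X$ for the $N\times p$ design and $Y$ for the $n\times T$ response matrix.

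**Lemma 6.** Suppose that for each $W\in\mathcal W$ we have a prior with the following properties.

- It gives $\Theta_\ell$ probability at least $0.9$, and $S=\frac12I+\Delta W$ for a fixed number $\Delta$.
- The marginal law of $X$ does not depend on $W$.
- Given $X$, the matrix $Y$ is centered Gaussian with covariance $V_0(X)+H(X)\otimes W\succeq\frac14I$.

If $\mathbb E\|H\|_F^2\le c_0T$ for a small absolute constant $c_0$, then $\mathcal R_\ell\gtrsim|\Delta|$.

**Proof.** Two centered Gaussian laws with covariances $V,V'\succeq\frac14I$ have Kullback–Leibler divergence at most $8\|V-V'\|_F^2$. So the mixtures have pairwise divergences at most $32c_0T^2$. By Fano's inequality, or Pinsker's when $T$ is bounded, every test errs with probability at least $1/3$ for some $W$. Apply this to the test that selects the hypothesis nearest to $\hat S$. With probability at least $1/3-1/10$, the parameter then lies in $\Theta_\ell$ and $\|\hat S-S\|_F\gtrsim|\Delta|\sqrt T$. ∎

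A first consequence is
$$\mathcal R_\ell\gtrsim\min(1,\varepsilon).\tag{5}$$
To prove it, take $\Sigma=I$. The choice $B=0$ gives $H=\Delta I_n$, which allows $\Delta=c\min(1,\sqrt{T/n})$. This suffices unless $T\le n\le p$.

In that case take $B=G(\Delta(I-W)/p)^{1/2}$, with $G$ a standard Gaussian $p\times T$ matrix. Then $H=\Delta(I-X_nX_n^\top/p)$, where $X_n$ is the labelled design, and $\mathbb E\|H\|_F^2=\Delta^2n(n+1)/p$. This allows $\Delta=c\min(1,\sqrt{Tp}/n)$. For small $c$ we have $\|B\|\le1$ with probability at least $0.9$.

**Lemma 7.** Let $G$ be a standard Gaussian $N\times p$ matrix, and put $\theta(s)=\mathbb E\operatorname{tr}(G^\top G+Ns)^{-1}$. This trace has variance at most $4\theta/(Ns)^2$. If $Ns\ge1$, then
$$s\theta+\frac\theta{1+\theta}\le\gamma+\frac2{Ns}.\tag{6}$$

**Proof.** The squared gradient of the trace is at most $4\operatorname{tr}(G^\top G+Ns)^{-3}$. The Poincaré inequality gives the variance bound.

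Let $g$ be one row, let $C$ be the resolvent without that row, and put $q=g^\top Cg$. The Sherman–Morrison formula gives $\gamma=s\theta+\mathbb E\frac q{1+q}$. We have $\bar q:=\mathbb Eq\ge\theta$, and
$$\operatorname{Var}q=2\mathbb E\operatorname{tr}C^2+\operatorname{Var}\operatorname{tr}C\le6\bar q/(Ns).$$
Finally, expanding about $\bar q$ gives $\mathbb E\frac q{1+q}\ge\frac{\bar q}{1+\bar q}-\frac{\operatorname{Var}q}{(1+\bar q)^2}$. This proves (6). ∎

For the rest of this section let $\gamma\ge1/2$, and put
$$\delta=\frac{\sqrt{TN}}n,\qquad\eta=\delta^{3/4},\qquad\mathcal I=\{\lambda\ge0:|\sqrt\lambda-\sqrt\gamma|\le1+\eta\}.$$
Then $\delta\asymp\varepsilon/\sqrt\gamma$ and $T/N\le\delta^2$. For $\ell>0$ put
$$s_*=\max(\gamma,1)\frac\ell{1-\ell}-\ell .$$

The next result turns the lower bound into an extrapolation problem. The data reveal a function $\psi$ only on the sample spectrum, which lies in $\mathcal I$ with high probability, whereas $S$ depends on $\psi(0)$.

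**Proposition 8.** Let $\psi(\lambda)=\int\frac s{s+\lambda}\,d\nu(s)$ for a signed measure $\nu$ on $(0,\infty)$. Suppose that, for some $L\ge1$:

**(a)** $\displaystyle\int\Big(1+s^{-1/2}+\frac{(\gamma-1)_++\delta^{2/3}}s\Big)d|\nu|\le C_1$.

**(b)** $L\big((1-\gamma)_++\delta^{2/3}\big)\le C_1$, and $\displaystyle\psi(\lambda)^2\le C_1\delta^2\Big(1+\frac L{1+L^2\lambda}\Big)$ on $\mathcal I$.

**(c)** If $\ell>0$, then $\nu$ is supported on $[(1+\eta)s_*,\infty)$.

Then $\mathcal R_\ell\gtrsim|\psi(0)|$ for small $\varepsilon$. The constants depend only on $C_1$ and, if $\ell>0$, on a positive lower bound for $\ell$.

**Proof.** *Step 1: reduction to few atoms.* Discard the mass below $\delta^2$, which is $O(\delta)$ by (a). Collapse the mass above $\gamma/\delta$ to one point of its support. Divide the remaining range into $O(\log(1/\delta))$ dyadic blocks.

On each block, use Carathéodory's theorem to replace each of $\nu_+,\nu_-$ by $O(\log(1/\delta))$ atoms in its support, preserving the moments up to order $q=\lceil\log(1/\delta)\rceil$. The function $s\mapsto s/(s+\lambda)$ is bounded by one on $\operatorname{Re}s>0$. So its Taylor polynomial of degree $q$ at the centre of a block has error $O(3^{-q})$ on the block, uniformly in $\lambda\ge0$.

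These changes alter $\psi$ by $O(\delta)$ on $\mathcal I\cup\{0\}$, and they preserve (a)–(c) up to constants. By (5) it suffices to prove $\mathcal R_\ell\gtrsim|\psi(0)|-O(\delta)$. So we may assume that $\nu$ has masses $\nu_j$ at $J\lesssim\log^2(1/\delta)$ points $s_j$. Put $K=JT$, so that $K/N\le J\delta^2\le\delta$.

*Step 2: the prior.* Draw $r=(r_1,\dots,r_J)$, with blocks $r_j\in\mathbb R^{p\times T}$, from the density proportional to
$$\det(I+rr^\top)^{-N/2}\exp\Big(-\frac N2\sum_js_j\|r_j\|_F^2\Big),$$
and set $\Sigma=(I+rr^\top)^{-1}$. The determinant cancels the one in the likelihood of $X$. Hence, given $X$, the columns of $r$ are independent and exactly centered Gaussian. Those of $r_j$ have covariance
$$C_j=(X^\top X+Ns_j)^{-1}.$$

Write $X=G\Sigma^{1/2}$, with $G$ standard Gaussian and independent of $r$. Put
$$Z=XX^\top/N,\qquad Z_0=GG^\top/N,\qquad m_0=\mathbb E\,N^{-1}\operatorname{tr}\psi(Z_0).$$
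For $W\in\mathcal W$ and a small constant $c$, set
$$B=\sqrt c\sum_jr_j\big(|\nu_j|I-\nu_jW\big)^{1/2},\qquad S=\tfrac12I+c(\psi(0)-m_0)W .$$
By (a), $\frac14I\preceq S\preceq I$. The law of $X$ does not depend on $W$.

Given $X$, the matrix $Y$ is centered Gaussian. We have $XC_jX^\top=Z(Z+s_j)^{-1}$ and $\psi(\lambda)=\psi(0)-\sum_j\nu_j\lambda/(\lambda+s_j)$. So the covariance of $Y$ has the form required by Lemma 6, with
$$H=\text{the leading }n\times n\text{ block of }c\big(\psi(Z)-m_0I\big).$$

*Step 3: trace bounds.* We have $\Sigma\preceq I$, and $\Sigma$ is the identity on a subspace of codimension at most $K$. Interlacing gives
$$0\le\operatorname{tr}s(Z+s)^{-1}-\operatorname{tr}s(Z_0+s)^{-1}\le K.\tag{7}$$
Apply the singular value bounds to $G$ and to its restriction to that subspace. Since $K/N\ll\eta$, the spectrum of $Z$ lies in $\mathcal I$ except with probability $O(e^{-\eta^2N/8})=O(\delta^2)$.

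For $s\ge\delta^{4/3}$ we have $1/(Ns)\le\sqrt s$. Considering $\theta\le s^{-1/2}$ and $\theta>s^{-1/2}$ separately in (6) gives $s\theta\le(\gamma-1)_++3\sqrt s$. The function $s\theta(s)$ is increasing. With (7), this yields for every $s>0$
$$\begin{aligned}s\,\mathbb E\operatorname{tr}(X^\top X+Ns)^{-1}&\le(\gamma-1)_++3\sqrt s+4\delta^{2/3},\\ \mathbb E\,N^{-1}\operatorname{tr}s(Z+s)^{-1}&\le(1-\gamma)_++3\sqrt s+4\delta^{2/3}.\end{aligned}\tag{8}$$
The two lines are equivalent, because their left sides differ by $\gamma-1$.

*Step 4: the hypotheses are close.* Condition (b), together with (8) at $s=L^{-2}$, gives
$$\mathbb E\,N^{-1}\operatorname{tr}\psi(Z)^2\lesssim\delta^2 .$$
By (a), the function $x\mapsto\psi(x^2)$ is $O(1)$-Lipschitz. So $N^{-1}\operatorname{tr}\psi(Z_0)$ is an $O(1/N)$-Lipschitz function of $G$. The Poincaré inequality and (7) now give
$$\mathbb E\big(N^{-1}\operatorname{tr}\psi(Z)-m_0\big)^2\lesssim K^2/N^2 .$$
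In particular, $|m_0|\lesssim\delta$.

The law of $U=\psi(Z)-m_0I$ is invariant under orthogonal conjugation. Hence every entry of its traceless part has second moment $\lesssim N^{-2}\mathbb E\operatorname{tr}U^2$. It follows that
$$\mathbb E\|H\|_F^2\lesssim c^2\Big(\frac{nK^2}{N^2}+\frac{n^2\delta^2}N\Big)\le c^2T(J^2\delta^2+1)\lesssim c^2T .$$

*Step 5: the parameters lie in $\Theta_\ell$.* Put $C=\sum_j|\nu_j|C_j$. Given $X$, the covariance of $B$ is at most $2c\,C\otimes I$. By Chevet–Gordon, (8) and (a),
$$\mathbb E\|B\|\lesssim\sqrt c\,\Big(\mathbb E\operatorname{tr}C+\sum_j\frac{T|\nu_j|}{Ns_j}\Big)^{1/2}\lesssim\sqrt c .$$
Thus $\|B\|\le1$ with probability at least $0.95$. This is all we need when $\ell=0$.

For $\ell>0$ we also need $\|r\|^2\le\theta_*:=1/\ell-1$. By the definition of $s_*$,
$$s_*\theta_*+\frac{\theta_*}{1+\theta_*}=\max(\gamma,1),\qquad s_*\theta_*\ge\ell\max(\gamma,1).$$
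Let $s=(1+\eta)s_*$. Evaluated at $\theta=\theta_*/(1+\eta\ell/2)$, the left side of (6) is at least $\max(\gamma,1)(1+\eta\ell)/(1+\eta\ell/2)$. For small $\delta$ this exceeds the right side. Hence
$$\theta(s)\le\theta_*/(1+\eta\ell/2).$$

By (c), every $C_j\preceq(X^\top X+Ns)^{-1}$. The latter matrix has norm at most $1/(Ns)\lesssim\theta_*/N$. By (7) and Lemma 7, its trace is at most $\theta(s)+O(\theta_*K/N)$ with probability $0.99$. Apply Chevet–Gordon and the Poincaré inequality conditionally on $X$. With probability at least $0.95$,
$$\|r\|\le\sqrt{\theta(s)}+O\big(\sqrt{\theta_*K/N}\big)\le\sqrt{\theta_*},$$
because $\sqrt{K/N}\lesssim\delta\log(1/\delta)\ll\eta$.

Lemma 6 now gives $\mathcal R_\ell\gtrsim|\psi(0)-m_0|\ge|\psi(0)|-O(\delta)$. ∎

We will produce $\nu$ by Stieltjes inversion. Suppose $\psi$ is holomorphic off $(-\infty,-s_0]$, real on the positive axis, and continuous up to each side of the open cut. Suppose also that $\psi(\lambda)=O(|\lambda+s_0|^{-1/2})$. Then Cauchy's formula gives the representation in Proposition 8, with
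$$d\nu(s)=-\frac1\pi\operatorname{Im}\psi(-s+i0)\,\frac{ds}s,\qquad s>s_0 .\tag{9}$$

## 4. Proofs of Theorems 1 and 3

### 4.1 The conformal map

Let $\gamma>1$ and $R=\sqrt\gamma$. Choose $c_*$ so that
$$c_*\int_0^a\frac{dv}{\sqrt{v(a-v)(1-av/\gamma)}}=\pi .$$
Then $\sqrt\ell\le c_*\le1$. The period of $c_*F$ around $[0,a]$ is $2\pi i$. So $\Phi=e^{c_*F}$ is holomorphic on $\mathbb C\setminus([0,a]\cup[\gamma/a,\infty))$. Its boundary values on the two sides of $[0,a]$ are conjugate and have modulus one.

Put $\rho=\Phi(R)$. The substitution $v\mapsto\gamma/v$ reverses the sign of $dF$, so $\Phi(u)\Phi(\gamma/u)=\rho^2$. Thus $|\Phi|=\rho$ on $|u|=R$. By the maximum principle, $1\le|\Phi|\le\rho$ in the slit disc. Also $\Phi(1)=\rho^\omega$.

For $a\le v\le R$ we have $\ell\le1-av/\gamma\le1$. It follows that
$$\omega\log\rho\asymp\log(e/a),\qquad(1-\omega)\log\rho\asymp\log\gamma,$$
with constants depending only on a positive lower bound for $\ell$. This proves the estimate of $1-\omega$ in Theorem 3. In the setting of either theorem, it also gives
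$$\min(\rho^\omega,\rho^{1-\omega})\lesssim1,\qquad\gamma^\omega\lesssim1,\qquad1-\omega\lesssim\min(1,\gamma-1),\qquad\log\rho\gtrsim1.\tag{10}$$

### 4.2 Upper bounds

For an integer $k\ge0$, the function $C_k=\frac12(\Phi^k+\Phi^{-k})$ is continuous across $[0,a]$. It is therefore holomorphic on the closed disc $|u|\le R$. It is bounded by $1$ on $[0,a]$ and by $\rho^k$ on the disc, and $C_k(1)\ge\frac12\rho^{k\omega}$.

Apply Proposition 4 to
$$f(t)=\frac1t\Big(1-\frac{C_k(1-t)}{C_k(1)}\Big).$$
The mean of $|t|^{-2}$ over $|t-1|=R$ is $1/(R^2-1)$. Hence
$$\mathcal R_\ell\lesssim\rho^{-k\omega}+\varepsilon+\varepsilon\rho^{k(1-\omega)}/\sqrt{\gamma-1}.$$
Round $\log(1/\varepsilon)/\log\rho$ to an integer $k$. Rounding down costs a factor of at most $\rho^\omega$, and rounding up at most $\rho^{1-\omega}$. By (10),
$$\mathcal R_\ell\lesssim\varepsilon^\omega\sqrt{1+1/(\gamma-1)} .$$
This is the upper bound in Theorem 3, and in Theorem 1 when $\gamma\ge\gamma':=1+1/\log(1/\varepsilon)$.

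If $|\gamma-1|\le1/\log(1/\varepsilon)$, use the radius and the function $f$ built for $\gamma'$. Then $\varepsilon_R\lesssim\varepsilon$, and $\varepsilon^{\omega(\gamma')}\asymp\varepsilon$ by (10). This gives $\mathcal R_\ell\lesssim\varepsilon\sqrt{\log(1/\varepsilon)}$. Smaller values of $\gamma$ are covered by Proposition 5.

### 4.3 Lower bounds

For $\gamma<1/2$, use (5). Otherwise let $L$ be as in Theorem 1.

*The case $\gamma>1$.* Build $\Phi$ and $\rho$ with $a'=a/(1+\eta)$ in place of $a$. This changes $\omega$ by $O(\eta)$. Indeed, after the substitution $v=aw$, both integrals in (1) change by a factor $1+O(\eta)$. Since $\delta^{O(\eta)}\asymp1$, we may keep the symbol $\omega$ for the new exponent.

Put $\lambda=1+\gamma-u-\gamma/u$. This map identifies $u$ with $\gamma/u$. It sends $u=1$ to $0$, the circle $|u|=R$ onto $[(R-1)^2,(R+1)^2]$, and both slits onto $(-\infty,-s_0]$, where
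$$s_0=(1-a')(\gamma/a'-1)\ge(1+\eta)s_* .$$
The function
$$\Psi_k=\tfrac12\big((\Phi/\rho)^k+(\rho/\Phi)^k\big)$$
is invariant under $u\mapsto\gamma/u$. So it is a holomorphic function of $\lambda$ off $(-\infty,-s_0]$. It satisfies $|\Psi_k|\le\rho^k$, and at $\lambda=0$ it is at least $\frac12\rho^{k(1-\omega)}$.

For $\lambda\in\mathcal I$ we have $|u|=R(1+O(\sqrt\eta))$. Near the circle, $|u\Phi'/\Phi|\lesssim1$. Therefore $|\Psi_k|\le e^{O(k\sqrt\eta)}\lesssim1$ on $\mathcal I$ whenever $k\lesssim\log(1/\delta)$.

To localize near $\lambda=0$, define
$$h=\sqrt{1+\lambda/s_0},\qquad w=\frac{h-1}{h+1},\qquad\Omega=\frac{\sin(L\sqrt w/2)}{L\sqrt w/2}.$$
On the slit plane $|w|<1$, so $\Omega$ is holomorphic there and $|\Omega|\le e^{L/2}$. On $\mathcal I$ we have
$$L\Omega^2\lesssim1+L/(1+L^2\lambda).$$
This is immediate when $L\lesssim1$. In the remaining case $\ell$ is fixed and $\gamma\le2$, and it follows from $w\asymp\lambda$.

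Set
$$\psi=A\,\Psi_k\,\Omega/h,\qquad A=\min\big(\delta\sqrt L,\ e^{-L/2}\rho^{-k}\big).$$
Then $|\psi|\le1/|h|$, so the measure (9) has total variation at most $1$. Since $s_0\gtrsim\gamma$, conditions (a)–(c) hold.

For small $\varepsilon$ we have $\delta\sqrt L\,e^{L/2}\le1$. Let $k_*\ge0$ solve $\delta\sqrt L\,e^{L/2}\rho^{k_*}=1$, and round it to an integer $k\lesssim\log(1/\delta)$. Rounding down loses at most a factor $\rho^{1-\omega}$ in $A\rho^{k(1-\omega)}$, and rounding up at most $\rho^\omega$. By (10),
$$\psi(0)\gtrsim\delta\sqrt L\,\rho^{k_*(1-\omega)}=\delta^\omega\sqrt L\,\big(\sqrt L\,e^{L/2}\big)^{-(1-\omega)}\asymp\varepsilon^\omega\sqrt L .$$
The last step uses $(1-\omega)L\lesssim1$ and $\gamma^\omega\lesssim1$.

*The case $1/2\le\gamma\le1$.* Take $s_0=(1+\eta)s_*$ and $\psi=\delta\sqrt L\,\Omega/h$. The same bounds verify (a)–(c), and $\psi(0)\asymp\varepsilon\sqrt L$.

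In both cases Proposition 8 gives the lower bound. This proves Theorems 1 and 3. ∎

## 5. Proof of Theorem 2

### 5.1 Upper bounds

The first regime is Proposition 5. In the others we apply Proposition 4 to $f=(1-g)/t$, where $g(0)=1$. The bias term is then $\sup_{[0,1]}t|g(t)|$.

*The range $1-\varepsilon^{2/3}\le\gamma\le2$.* Put
$$d=\max(\gamma-1,\varepsilon^{2/3}),\qquad R=\sqrt{1+d},\qquad x=d/\varepsilon^{2/3},\qquad m=\tfrac12\log(ex),$$
and take
$$w=\frac t{t+2(R-1)},\qquad g=(1-w)\Big(\frac{\sin(m\sqrt w)}{m\sqrt w}\Big)^2 .$$
On $[0,1]$ we have $t|g|\le2(R-1)/m^2$. On the disc $|t-1|\le R$ we have $|w|\le1$, and so $|g|\le2e^{2m}$. Therefore
$$\mathcal R_0\lesssim\frac d{m^2}+\frac{\varepsilon e^{2m}}{\sqrt d}\lesssim\frac d{m^2}+\frac d{\sqrt x}\lesssim\frac d{m^2}.$$
This covers the second and third regimes.

*The range $\gamma\ge2$.* Put $R=\sqrt\gamma$ and $k=\lfloor\log(1/\varepsilon)/(8\log\gamma)\rfloor$. If $k=0$, use $\mathcal R_0\le1$. Otherwise take
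$$g(t)=\frac{1-\mathsf T_k(1-2t)}{2k^2t},$$
where $\mathsf T_k$ is the Chebyshev polynomial. Then $t|g|\le k^{-2}$ on $[0,1]$, and $\|f\|_R\lesssim(7R)^k\le\gamma^{4k}$. Hence $\mathcal R_0\lesssim k^{-2}+\sqrt\varepsilon\lesssim k^{-2}$.

### 5.2 Lower bounds

For $\gamma<1/2$, use (5). Otherwise, for an integer $k\ge1$ and an amplitude $A>0$, put
$$\chi(z)=\Big(\frac{1-z}{1+z}\Big)^k\frac{1+4kz}{(1+kz)^2},\qquad\psi(\lambda)=A\,\chi\big(\sqrt{\lambda/\gamma}\big).$$
Then $\psi(0)=A$, and $|\chi|\lesssim1/(1+k|z|)$ on $\operatorname{Re}z\ge0$.

The function $\chi$ has real Taylor coefficients, is $O(1)$ on $|z|\le1/(2k)$, and satisfies $\chi'(0)=0$. So for $y>0$,
$$|\operatorname{Im}\chi(iy)|\lesssim\min\{(ky)^3,(ky)^{-1}\}.$$
The measure (9), with $s_0=0$, therefore satisfies $\int s^{-q}d|\nu|\lesssim A(k^2/\gamma)^q$ for $q=0,\frac12,1$. Condition (a) holds as soon as
$$A\Big(k+k^2\,\frac{(\gamma-1)_++\delta^{2/3}}\gamma\Big)\lesssim1.\tag{11}$$

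If $\gamma\ge1+\varepsilon^{2/3}$, then on $\mathcal I$ the variable $z=\sqrt{\lambda/\gamma}$ satisfies $|1-z|\le(1+\eta)/\sqrt\gamma\le\gamma^{-1/4}$. In that case
$$\psi(\lambda)^2\lesssim\frac{A^2\gamma^{-k/2}}{1+k^2\lambda/\gamma}\qquad\text{on }\mathcal I.\tag{12}$$

It remains to choose the parameters.

*For $1/2\le\gamma\le1+\varepsilon^{2/3}$,* take
$$k=L=\big\lceil\min(|1-\gamma|^{-1},\varepsilon^{-2/3})\big\rceil,\qquad A=\delta\sqrt k .$$
Then (11) follows from $\delta k^{3/2}\lesssim1$. Condition (b) follows from $|\chi|\lesssim1/(1+k|z|)$.

*For $\varepsilon^{2/3}\le d:=\gamma-1\le1$,* put $m=\log(ed/\varepsilon^{2/3})$ and take
$$k=\lceil6m/\log\gamma\rceil,\qquad A=\frac1{dk^2}\asymp\frac d{m^2},\qquad L=\frac1d .$$
Then (11) holds. Since $\gamma^{-k/2}\le\varepsilon^2/d^3$ and $k\gtrsim L$, the bound (12) gives (b).

*For $\gamma\ge2$,* take
$$k=\lceil4\log(1/\delta)/\log\gamma\rceil\asymp1+\frac{\log(1/\varepsilon)}{\log\gamma},\qquad A=k^{-2},\qquad L=1 .$$
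Then (11) holds, and (12) gives $|\psi|\lesssim\delta$ on $\mathcal I$.

In each case Proposition 8 gives $\mathcal R_0\gtrsim A$, which is the stated rate. ∎
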